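\documentclass[a4paper,reqno,11pt]{article}
\usepackage[hmargin=2cm,vmargin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,framed}
\usepackage[colorlinks=true]{hyperref}

\def\Z{\mathbb Z}\def\C{\mathbb C}\def\R{\mathbb R}
\def\e{\mathrm e}\def\i{\mathrm i}\def\d{\mathrm d}
\def\E{\mathsf E}\def\Op{\mathsf O}\def\V{\mathsf V}
\def\x{\mathsf x}\def\p{\mathsf p}\def\y{\mathsf y}
\def\M{\mathfrak M}\def\wh{\widehat}\def\wt{\widetilde}
\def\re{\operatorname{Re}}\def\im{\operatorname{Im}}
\def\be{\begin{equation}}\def\ee{\end{equation}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Roman{theoremintro}}
\numberwithin{equation}{section}

\begin{document}

\title{Integrable equations for the spectral determinants of quantum mirror curves}
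\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the spectral determinant of the quantized mirror curve of a toric Calabi--Yau threefold, for an arbitrary Newton polygon and an arbitrary Planck constant $\hbar>0$.
We show that it continues meromorphically in the mass parameters, and that its values along a generic lattice of masses solve the Hirota--Miwa equation with an explicit quasi-periodicity.
This proves the conjecture of Bonelli, Grassi, and Tanzini that such determinants are $q$-Painlev\'e tau functions, for all polygons with one interior point, and extends it to every genus.
The $q$-Painlev\'e III$_3$, $q$-Painlev\'e VI, and $q$-Toda equations are derived explicitly.
The proof rests on the fact that shifting a mass by $2\pi\i$ leaves the operator unchanged and alters its domain by one dimension.
\end{abstract}

\section{Introduction and results}

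\subsection{Quantum mirror curves and their spectral determinants}

Let $\hbar>0$, and let $\x$ and $\p=-\i\hbar\,\partial_x$ be the position and momentum operators on $L^2(\R)$.
For $v,v'\in\C^2$ we write $v\wedge v'=v_1v_2'-v_2v_1'$ and $\E(v)=\exp(v_1\x+v_2\p)$, so that
\be\label{eq:weyl}
\E(v)\E(v')=\e^{\i\hbar\,v\wedge v'/2}\,\E(v+v').
\ee
Let $\Delta\subset\R^2$ be a convex lattice polygon.
We list the lattice points of its boundary counterclockwise as $P_1,\dots,P_r$, starting at a vertex, and set $u_i=P_{i+1}-P_i$ with $P_{r+1}=P_1$.
For a side $a$ of $\Delta$, let $P^a$ be its first vertex, $u_a$ its primitive direction, and $I_a$ the set of $i$ such that $[P_i,P_{i+1}]$ lies on $a$.
The space of {\it masses} is $\M=\{m\in\C^r:\sum_im_i=0\}$.
Each $m\in\M$ determines boundary coefficients $c_P$ through $c_{P_1}=1$ and
\be\label{eq:R}
R_a(\xi):=\sum_{l=0}^{|I_a|}c_{P^a+lu_a}\e^{l\xi}=c_{P^a}\prod_{i\in I_a}\bigl(1+\e^{\xi-m_i}\bigr)\qquad\mbox{for every side }a.
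\ee
Fix also $\mu_1,\dots,\mu_g\in\C^2$ whose real parts lie in the interior of $\Delta$. The {\it quantum curve} is
\be\label{eq:O}
\Op(m;\kappa)=\sum_{i=1}^rc_{P_i}\E(P_i)+\V,\qquad \V=\sum_{j=1}^g\kappa_j\E(\mu_j),\qquad\kappa\in\C^g.
\ee
For real $m$ all the $c_P$ are positive.
The quadratic form of $\Op(m;0)$ then defines a Hilbert space on which $\Op(m;0)^{-1}\V$ is trace-class (see Section~\ref{sec:2}), and we set
\be\label{eq:Xi}
\Xi(m;\kappa)=\det\bigl(1+\Op(m;0)^{-1}\V\bigr).
\ee

When the $\mu_j$ are the interior lattice points of $\Delta$, the operator~\eqref{eq:O} quantizes the mirror curve of the toric Calabi--Yau threefold associated with $\Delta$.
In that case $\Xi$ is the spectral determinant of Grassi, Hatsuda, and Mari\~no~\cite{GHM} and of Codesido, Grassi, and Mari\~no~\cite{CGM}.
Their {\it TS/ST conjecture} expresses it through topological string amplitudes.
For instance, if $g=1$ and $\mu_1=0$, then $\Xi=\det(1+\kappa\rho)$, where $\rho$ is the inverse of the Friedrichs extension of $\Op(m;0)$.
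The trace-class property was first established in~\cite{KM,LST}, for several families of polygons.
We allow arbitrary exponents $\mu_j$ because non-integer ones occur in M2-brane matrix models.

\begin{framed}
\begin{theoremintro}\label{thm:1}
The function $\Xi(m;\kappa)$ extends meromorphically to $\M\times\C^g$.
For $m$ outside an analytic hypersurface of $\M$, the extension is entire in $\kappa$.
\end{theoremintro}
\end{framed}

Section~\ref{sec:thm1} contains the proof.
Put $|n|=\sum_in_i$ and $\Z^r_0=\{n\in\Z^r:|n|=0\}$.
The expression~\eqref{eq:O} is unchanged under $m\mapsto m+2\pi\i n$ for $n\in\Z^r_0$.
The continuation of $\Xi$ is not, as the explicit traces in~\cite{KMZ} already show.
Our main result describes its dependence on $n$.

\subsection{The Hirota--Miwa equation and the conjecture of Bonelli--Grassi--Tanzini}

Let $e_1,\dots,e_r$ be the standard basis of $\Z^r$.
For each side choose $u_a^*\in\Z^2$ with $u_a\wedge u_a^*=1$, and put $u_i^*=u_a^*$ for $i\in I_a$.
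For $v\in\Z^2$ and $n\in\Z^r$ define $D(v)=(u_i\wedge v)_{i=1}^r\in\Z_0^r$ and
\be\label{eq:gamma}
\kappa^v=\bigl(\e^{2\pi\i\,v\wedge\mu_j}\kappa_j\bigr)_{j=1}^g,\qquad
\gamma_v(n)=\exp\biggl[\frac{2\pi}\hbar\sum_{i=1}^r(v\wedge u_i^*)\,n_i\Bigl(m_i+\pi\i\bigl(n_i+u_i\wedge v\bigr)\Bigr)\biggr].
\ee
Note that $\kappa^v=\kappa$ if all the $\mu_j$ are lattice points.

\begin{framed}
\begin{theoremintro}\label{thm:2}
For $m$ outside a countable union of hypersurfaces of $\M$, there are nonzero constants $C_n$, $n\in\Z^r_0$, with $C_0=1$, such that the entire functions
\[
\tau_n(\kappa)=C_n\,\Xi(m+2\pi\i n;\kappa)
\]
have the following properties. For all $1\leq i<j<k<l\leq r$ and all $n\in\Z^r$ with $|n|=-2$,
\be\label{eq:hirota}
\tau_{n+e_i+e_k}\,\tau_{n+e_j+e_l}=\tau_{n+e_i+e_j}\,\tau_{n+e_k+e_l}+\tau_{n+e_i+e_l}\,\tau_{n+e_j+e_k}.
\ee
For all $v\in\Z^2$ and $n\in\Z^r_0$,
\be\label{eq:period}
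\tau_{n+D(v)}(\kappa^v)=C_{D(v)}\,\gamma_v(n)\,\tau_n(\kappa).
\ee
\end{theoremintro}
\end{framed}

We prove this in Section~\ref{sec:thm2}.
Equation~\eqref{eq:hirota} is the {\it Hirota--Miwa equation}, or octahedron recurrence.
Together with~\eqref{eq:period} it is the bilinear form of the non-autonomous cluster integrable system of $\Delta$, with parameter
\be
q=\e^{4\pi^2\i/\hbar}.
\ee
We recall these systems briefly.
Goncharov and Kenyon~\cite{GK} attach to $\Delta$ a class of {\it minimal} bipartite graphs on the torus.
The graphs are related by local {\it spider moves}, under which face weights change by cluster mutations.
The face weights of an edge-weighted graph have product~$1$.
Bershtein, Gavrylenko, and Marshakov~\cite{BGM,BGM2} deautonomize the dynamics by allowing the product to be $q$.
For the sixteen polygons with one interior lattice point, they show that this gives the $q$-Painlev\'e equations with symmetry types up to $E_6^{(1)}$.
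The faces of the universal cover of a minimal graph are labelled by the {\it discrete Abel map} $f\mapsto n(f)\in\Z^r_0$ of Fock~\cite{Fock}, recalled in Section~\ref{sec:cluster}.

\begin{corollary}\label{cor:cluster}
Let all the $\mu_j$ be lattice points, let $m$ be as in Theorem~\ref{thm:2}, and let $\kappa$ be such that no $\tau_n(\kappa)$ vanishes.
On the universal cover of a minimal graph, give the edge between faces $f$ and $f'$ the weight $1/(\tau_{n(f)}\tau_{n(f')})$.
Then the face weights are $\Z^2$-periodic, their product over the faces of the torus is $q^{\pm1}$ (according to orientation), and they change by a cluster mutation under every spider move.
\end{corollary}

The conjecture that spectral determinants of quantum mirror curves are $q$-Painlev\'e tau functions is due to Bonelli, Grassi, and Tanzini~\cite{BGT}.
For local $\mathbb P^1\times\mathbb P^1$ they derived the equation from the TS/ST conjecture, tested it, and asked for a direct proof~\cite[Section~3.2]{BGT}.
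Related identities for ABJM theory had been conjectured in~\cite{GHM2}.
The proposal was later extended to the $q$-Toda equations~\cite{Nosaka,GGH} and to $q$-Painlev\'e VI~\cite{BGKNT,MN}.
These extensions rest on the TS/ST conjecture or on computations at low order in $\kappa$.

Proofs are available in a scaling limit $\hbar\to\infty$~\cite{BGT0,GGH}, where the equations become differential and the determinants belong to the class of Toda solutions studied by Widom~\cite{Widom}.
We know of no published proof at finite $\hbar$ for any of these mirror curves.
(The Fredholm determinant for $q$-Painlev\'e VI in~\cite{DR} is a different one, built from Riemann--Hilbert data.)
Our argument does not use the TS/ST conjecture.
We do not treat the types $E_7^{(1)}$ and $E_8^{(1)}$, which require polygons with non-generic coefficients.

\medskip

The strategy has a parallel in the work of Cafasso and Ruzza~\cite{CR} on the finite-temperature discrete Bessel process.
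There, a unit shift of the lattice parameter is a rank-one perturbation of a Fredholm determinant.
After dressing, all the shifted problems have the same singular data, and a Toda equation follows for an arbitrary deformation $\sigma$ of the kernel.
Here $\V$ plays the role of $\sigma$.
All the shifted determinants belong to one difference operator, and a unit shift adds or removes one admissible asymptotic behavior along a ray in phase space.
To make this precise we adapt the relative index theorem for manifolds with cylindrical ends~\cite{LM}.
The bilinear identity is then a Pl\"ucker relation, as in Sato's theory~\cite{SW}.

\subsection{The \texorpdfstring{$q$}{q}-Toda and \texorpdfstring{$q$}{q}-Painlev\'e III\texorpdfstring{$_3$}{3} equations}

For the unit square the constants $C_n$ can be eliminated.
Write $\Xi(t;\kappa)$ for the determinant of
\be\label{eq:square}
1+\e^{\x}+\e^{\p}+\e^{t}\e^{\x+\p}+\sum_{j=1}^g\kappa_j\e^{\alpha_j\x+\beta_j\p},\qquad 0<\re\alpha_j,\ \re\beta_j<1,
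\ee
and abbreviate $(\e^{-2\pi\i\alpha_j}\kappa_j)_j$ to $\e^{-2\pi\i\alpha}\kappa$, and so on.

\begin{framed}
\begin{theoremintro}\label{thm:3}
As meromorphic functions of $t\in\C$,
\begin{multline}\label{eq:thm3}
\bigl(1+\e^{2\pi t/\hbar}\bigr)\,\Xi(t+2\pi\i;\kappa)\,\Xi\bigl(t-2\pi\i;\e^{-2\pi\i(\alpha+\beta)}\kappa\bigr)\\
=\Xi(t;\kappa)\,\Xi\bigl(t;\e^{-2\pi\i(\alpha+\beta)}\kappa\bigr)+\e^{2\pi t/\hbar}\,\Xi\bigl(t;\e^{-2\pi\i\alpha}\kappa\bigr)\,\Xi\bigl(t;\e^{-2\pi\i\beta}\kappa\bigr).
\end{multline}
\end{theoremintro}
\end{framed}

For the proof see Section~\ref{sec:thm3}.
If $\alpha_j=\beta_j=j/N$ for $1\leq j<N$, then~\eqref{eq:square} is the quantum curve of the $Y^{N,0}$ geometry, with Planck constant $\hbar/N$.
Let $T_l(t)=\Xi\bigl(t;(\e^{(t-2\pi\i l)j/N}\kappa_j)_j\bigr)$ for $l\in\Z/N\Z$.
Then~\eqref{eq:thm3} becomes the $q$-Toda system predicted in~\cite{GGH},
\be\label{eq:toda}
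\bigl(1+\e^{2\pi t/\hbar}\bigr)\,T_l(t+2\pi\i)\,T_l(t-2\pi\i)=T_{l-1}(t)\,T_{l+1}(t)+\e^{2\pi t/\hbar}\,T_l(t)^2.
\ee
Now take $N=2$, $\hbar=2\hbar_0$, and $t=-\hbar_0\xi/2\pi$.
Then $T_0$ is the determinant $\Xi_{\mathbb F_0}(\kappa,\xi)$ of $\e^{\x}+\e^{\hbar_0\xi/2\pi}\e^{-\x}+\e^{\p}+\e^{-\p}+\kappa$ with $[\x,\p]=\i\hbar_0$.
We obtain exactly the $q$-Painlev\'e III$_3$ equation conjectured in~\cite{BGT}:
\be
(1+\e^{-\xi/2})\,\Xi_{\mathbb F_0}\bigl(-\kappa,\xi+\tfrac{4\pi^2\i}{\hbar_0}\bigr)\,\Xi_{\mathbb F_0}\bigl(-\kappa,\xi-\tfrac{4\pi^2\i}{\hbar_0}\bigr)=\Xi_{\mathbb F_0}(\kappa,\xi)^2+\e^{-\xi/2}\,\Xi_{\mathbb F_0}(-\kappa,\xi)^2.
\ee
The case $g=1$ with arbitrary $\alpha,\beta$ is the quantum curve of the mass-deformed ABJM theory considered in~\cite{Nosaka}; we do not rederive the dictionary with the matrix model.

\subsection{Organization of the rest of the paper}

Section~\ref{sec:2} introduces exponentially weighted spaces on phase space and inverts the operator attached to one side of $\Delta$.
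In Section~\ref{sec:3} we show that $\Op$ is Fredholm on these spaces and describe the effect of changing the weight.
Sections~\ref{sec:thm1}, \ref{sec:thm2}, and~\ref{sec:thm3} are devoted to the three theorems.
Corollary~\ref{cor:cluster} is proved in Section~\ref{sec:cluster}, and $q$-Painlev\'e VI is derived in Section~\ref{sec:PVI}.
Appendix~\ref{app} contains a comparison lemma for determinants.

\section{Preliminaries on weighted spaces}\label{sec:2}

For $z\in\R^2$ let $\phi_z(x)=(\pi\hbar)^{-1/4}\exp\bigl(-(x-z_1)^2/2\hbar+\i z_2x/\hbar\bigr)$ be the coherent state at $z$.
We identify a vector $\psi$ with the function $\psi(z)=(2\pi\hbar)^{-1/2}\langle\phi_z,\psi\rangle$ on phase space.
This maps $L^2(\R)$ isometrically onto the range of an orthogonal projector $\Pi$ in $L^2(\R^2)$, whose kernel has modulus $C\e^{-|z-z'|^2/4\hbar}$; see~\cite[Chapter~1]{Folland}.
For a Lipschitz function $w:\R^2\to\R$ let
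\[
H_w=\{\psi:\ \e^w\psi\in L^2(\R^2),\ \Pi\psi=\psi\}.
\]
This is a Hilbert space with dual $H_{-w}$. The coherent states span a dense subspace of it, and
\be\label{eq:pointwise}
|\psi(z)|\leq C\e^{-w(z)}\|\psi\|_{H_w}.
\ee
We call a vector {\it negligible} if it lies in every $H_w$, and an operator negligible if it maps every $H_w$ boundedly into every $H_{w'}$.
Negligible operators are compact, by the next lemma.

The operator $\E(v)$ sends coherent states to multiples of coherent states. A Gaussian computation gives
\be\label{eq:shift}
|(\E(v)\psi)(z)|=C_v\,\e^{\re v\cdot z}\,|\psi(z+z_v)|
\ee
for some $C_v>0$ and $z_v\in\R^2$.
Thus $\E(v):H_{w+\re v\cdot z}\to H_w$ is an isomorphism, and the kernel $K_v$ of $\E(v)\Pi$ is $\mathrm O(\e^{\re v\cdot z-c|z-z'|^2})$.

A {\it cutoff} is a smooth function $\chi$ on $\R^2$ which is homogeneous of degree zero for $|z|\geq1$. We write $\wh\chi=\Pi\chi\Pi$.
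If two cutoffs have disjoint supports in $|z|\geq1$, then $\wh\chi\,\wh\chi'$ is negligible, by the Gaussian decay of $\Pi$.

\begin{lemma}\label{lem:local}
Let $w,w'$ be Lipschitz, let $\chi$ be a cutoff, and put $F=w'+\re v\cdot z-w$. Consider operators from $H_w$ to $H_{w'}$.

\noindent{\it(i)} If $F$ is bounded above on $\operatorname{supp}\chi$, then $\wh\chi\,\E(v)$ and $\E(v)\wh\chi$ are bounded.
If $F\leq C-c|z|$ there, with $c>0$, they belong to every Schatten class.

\noindent{\it(ii)} If $F$ is bounded above on $\operatorname{supp}\nabla\chi$, then $[\E(v),\wh\chi]$ is compact.
\end{lemma}
\begin{proof}
The three operators are $\Pi\chi K_v$, $K_v\chi\Pi$, and $\Pi[K_v,\chi]\Pi$.
Since the weights are Lipschitz, boundedness in (i) follows from the Schur test.
By~\eqref{eq:pointwise}, the inclusion $H_{w'+c|z|}\subset H_{w'}$ is Hilbert--Schmidt for every $c>0$.
It is a product of arbitrarily many such inclusions, so it lies in every Schatten class. This proves (i).

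The kernel $K_v(z,z')(\chi(z')-\chi(z))$ vanishes unless the segment $[z,z']$ meets $\operatorname{supp}\nabla\chi$, and $\nabla\chi=\mathrm O(1/|z|)$.
After inserting the weights, this kernel is therefore $\mathrm O\bigl((1+|z|)^{-1}\e^{-c|z-z'|^2}\bigr)$, which gives (ii).
\end{proof}

Let $\nu_a=(u_{a,2},-u_{a,1})$ be the outer normal of the side $a$, so that $v\cdot\nu_a=v\wedge u_a$.
The rays $\R_+\nu_a$ cut the plane into open {\it sectors}, one for each vertex of $\Delta$.
From now on a {\it weight} is a continuous function $w$ that is linear on each sector.
It is determined by the numbers $\rho_a=w(\nu_a)$, which are arbitrary.
The support function $h(z)=\max_{v\in\Delta}v\cdot z$ is a weight. We set
\be
X_w=H_{w+h/2},\qquad Y_w=H_{w-h/2}.
\ee
By Lemma~\ref{lem:local}, $\Op:X_w\to Y_w$ is bounded and $\V:X_w\to Y_w$ lies in every Schatten class.
For real $m$, the form $\langle\psi,\Op(m;0)\psi\rangle=\sum_Pc_P\|\E(P/2)\psi\|^2$ is equivalent to $\|\psi\|^2_{X_0}$, by~\eqref{eq:shift}.
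Hence $\Op(m;0):X_0\to Y_0=X_0^*$ is an isomorphism, and~\eqref{eq:Xi} is a Fredholm determinant on $X_0$.

\medskip

Fix a side $a$ and drop it from the notation $u,u^*,\nu$.
We use the coordinates $y=u\cdot z$ and $s=-u^*\cdot z$, in which $\nu$ is the point $y=0$, $s=1$.
Let $\y=u_1\x+u_2\p$.
By~\eqref{eq:weyl}, the terms of $\Op$ with exponents on $a$ add up to
\be\label{eq:Oa}
\Op_a=\E(P^a/2)\,R_a(\y)\,\E(P^a/2).
\ee
Let $\delta_0$ be a nonzero tempered distribution with $\y\delta_0=0$, and put $\delta_\eta=\E(-\i\eta u^*/\hbar)\delta_0$ for $\eta\in\C$.
Then $\y\delta_\eta=\eta\delta_\eta$, and
\be\label{eq:action}
\E(\alpha u+\beta u^*)\,\delta_\eta=\e^{\alpha(\eta+\i\hbar\beta/2)}\,\delta_{\eta+\i\hbar\beta}.
\ee
A rotation of phase space permutes the coherent states up to phases and turns $\y$ into a multiple of $\x$.
It follows that
\be\label{eq:delta}
\delta_\eta(z)=\mathrm O\bigl(\e^{-cy^2-s\im\eta/\hbar}\bigr),\qquad
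\delta_\eta(s\nu)=C(\eta)\,\e^{\i\theta(s)}\,\e^{\i s\eta/\hbar},
\ee
where $C(\eta)\neq0$ and $\theta$ is real and independent of $\eta$.
Derivatives in $\eta$ obey the same bound, up to powers of $|s|$.

The roots of $R_a$ are
\be
\xi_{i,k}=m_i+\pi\i(2k+1),\qquad i\in I_a,\ k\in\Z.
\ee
We call a weight $w$ {\it admissible} if, for every $a$, no root of $R_a$ lies on the line $\im\xi=\hbar\rho_a$. We then put
\be
N_i(w)=\min\{k:\ \im\xi_{i,k}>\hbar\rho_a\},\qquad i\in I_a.
\ee
Let $S_a$ be the union of $\R_+\nu_a$ and the two adjacent sectors.
Extend $w$ and $h$ from $S_a$ to functions that are linear on each of the half-planes $\pm y\geq0$.
Denote by $X^a_w$ and $Y^a_w$ the spaces defined with these extensions.

\begin{lemma}\label{lem:side}
If $w$ is admissible, then $\Op_a:X_w^a\to Y_w^a$ has a bounded inverse $G_{a,w}$.
If $w'$ is also admissible and the roots of $R_a$ are simple, then $G_{a,w}-G_{a,w'}$ maps $Y^a_w\cap Y^a_{w'}$ into the span of the vectors $\E(-P^a/2)\delta_\xi$, where $\xi$ runs over the roots between the two lines.
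\end{lemma}
\begin{proof}
Let $\ell=|I_a|$ and $\rho=\rho_a$.
The extension of $h$ is $P^a\cdot z+\ell y_+$, and that of $w$ is $\rho s+\omega(y)$ with $\omega$ piecewise linear.
By~\eqref{eq:Oa}, it suffices to study
\[
R_a(\y):H_{\rho s+\omega+\ell y_+/2}\to H_{\rho s+\omega-\ell y_+/2}.
\]
If $\psi=\int_\R f(\eta)\delta_\eta\,\d\eta$, then by Parseval's identity $\int|\psi(z)|^2\d s$ is the convolution of $|f|^2$ with a Gaussian.
So, for any Lipschitz $\omega$, the space $H_{\omega(y)}$ consists of the integrals with $\e^\omega f\in L^2$.
Applying $\E(\rho u^*)$, we see that $H_{\rho s+\omega(y)}$ consists of the integrals $\int_{\R+\i\hbar\rho}f(\eta)\delta_\eta\,\d\eta$ with $\e^{\omega(\re\eta)}f\in L^2$.
In this description $R_a(\y)$ multiplies $f$ by $R_a(\eta)$.
By admissibility $|R_a(\eta)|\asymp\e^{\ell(\re\eta)_+}$ on the line, and the first claim follows.

For a coherent state, $f$ is an entire Gaussian that does not depend on $\rho$.
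The two inverses then differ by the residues of $f(\eta)\delta_\eta/R_a(\eta)$ between the lines.
Coherent states span a dense subspace of $Y^a_w\cap Y^a_{w'}$, so the second claim follows by continuity.
\end{proof}

\section{Fredholm theory of the quantum curve}\label{sec:3}

Fix cutoffs $\chi_a$ with $\sum_a\chi_a=1$ and $\operatorname{supp}\chi_a\subset S_a$ in $|z|\geq1$.
In particular $\chi_a=1$ on a conic neighborhood of $\R_+\nu_a$ at infinity.
Fix also cutoffs $\wt\chi_a$, supported in $S_a$ in the same sense, which equal $1$ on a conic neighborhood of $\operatorname{supp}\chi_a$.
There is $c>0$ such that every exponent $v$ of $\Op-\Op_a$ satisfies
\be\label{eq:gain}
\re v\cdot z\leq h(z)-c|z|\qquad\mbox{for }z\in\operatorname{supp}\wt\chi_a,\ |z|\geq1.
\ee

\begin{proposition}\label{prop:fredholm}
For every $m,\kappa$ and every admissible $w$, the operator $\Op:X_w\to Y_w$ is Fredholm.
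\end{proposition}
\begin{proof}
Write $G_a=G_{a,w}$ and $G=\sum_a\wh{\wt\chi}_aG_a\wh\chi_a$.
This is bounded from $Y_w$ to $X_w$ by Lemmas~\ref{lem:local} and~\ref{lem:side}, because the weights agree with their extensions on $S_a$. We have
\begin{align*}
\Op G&=\sum_a\wh{\wt\chi}_a\wh\chi_a+\sum_a\Bigl([\Op,\wh{\wt\chi}_a]+\wh{\wt\chi}_a(\Op-\Op_a)\Bigr)G_a\wh\chi_a,\\
G\Op&=\sum_a\wh{\wt\chi}_a\wh\chi_a+\sum_a\wh{\wt\chi}_aG_a\Bigl([\wh\chi_a,\Op_a]+\wh\chi_a(\Op-\Op_a)\Bigr).
\end{align*}
In each line the first sum is the identity plus a negligible operator.
The second sum is compact, by Lemma~\ref{lem:local} and~\eqref{eq:gain}.
\end{proof}

We now construct approximate solutions concentrated along the rays. By~\eqref{eq:weyl},
\[
\E(-P^a/2)\,\Op\,\E(-P^a/2)-R_a(\y)
\]
is a linear combination of operators $\E(\alpha u+\beta u^*)$ with $\re\beta>0$.
Let $\mathcal D_a$ be the set of finite sums of these numbers $\beta$, including $0$.
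Only finitely many of its elements have real part below any given bound.
We call $m$ {\it non-resonant} if
\be
m_i-m_j\notin2\pi\i\Z+\i\hbar\mathcal D_a\qquad\mbox{for all sides $a$ and all distinct }i,j\in I_a.
\ee
This excludes countably many hyperplanes and implies that the roots of each $R_a$ are simple.

Assume that $m$ is non-resonant, and let $M_\eta$ be the span of $\delta_\eta$ and all its derivatives in $\eta$.
By~\eqref{eq:action}, $\E(\alpha u+\beta u^*)$ maps $M_\eta$ into $M_{\eta+\i\hbar\beta}$.
The operator $R_a(\y)$ maps $M_\eta$ onto itself. Its kernel is $\C\delta_\eta$ if $\eta$ is a root and is trivial otherwise.
For $i\in I_a$ and $k\in\Z$, induction on $\re d$ therefore gives a formal solution of $\Op\Psi=0$ of the form
\be\label{eq:formal}
\Psi_{i,k}=\E(-P_i/2)\,\delta_{\xi_{i,k}}+\E(-P^a/2)\sum_{d\in\mathcal D_a\setminus\{0\}}f_d,\qquad f_d\in M_{\xi_{i,k}+\i\hbar d}.
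\ee
Its first term is a nonzero multiple of $\E(-P^a/2)\delta_{\xi_{i,k}}$.
The point $\xi_{i,k}+\i\hbar d$ is a root only if $\hbar d\in2\pi\Z$, a condition that does not involve $m$.
In that case we require $f_d$ to have no component along $\delta_{\xi_{i,k}+\i\hbar d}$.
Then each $f_d$ is uniquely determined, polynomial in $\kappa$, and meromorphic in $m$.

The {\it quasi-mode} $\psi_{i,k}$ is obtained by truncating~\eqref{eq:formal} to $\re d\leq L$ and applying $\wh\chi_a$.
By~\eqref{eq:delta}, the commutator $[\Op,\wh\chi_a]$ sends the truncated sum to a negligible vector.
Also, on $S_a$ the vector $\E(\mp P^a/2)\delta_\eta$ is $\mathrm O(\e^{-cy^2\mp h/2-s\im\eta/\hbar})$.
Given an admissible $w$, we conclude the following for all large $L$:
\begin{itemize}
\item $\Op\psi_{i,k}\in Y_w$;
\item increasing $L$ changes $\psi_{i,k}$ by an element of $X_w$;
\item $\psi_{i,k}\in X_w$ if $k\geq N_i(w)$.
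\end{itemize}
We always take $L$ large enough for the finitely many weights and quasi-modes in use.

\begin{proposition}\label{prop:reg}
Let $m$ be non-resonant and let $w\leq w'$ be admissible.
Let $\mathcal N$ be the span of the $\psi_{i,k}$ with $N_i(w)\leq k<N_i(w')$.
These quasi-modes are linearly independent modulo $X_{w'}$, and
\be\label{eq:reg}
\{\psi\in X_w:\ \Op\psi\in Y_{w'}\}=X_{w'}\oplus\mathcal N.
\ee
\end{proposition}
\begin{proof}
Take a nontrivial combination of these quasi-modes, and a side $a$ that occurs in it.
By~\eqref{eq:delta}, its dominant part at $z=s\nu_a$, as $s\to+\infty$, is a phase times $\e^{-sh(\nu_a)/2}\sum_\xi b_\xi\e^{\i s\xi/\hbar}$.
Here $b_\xi\neq0$, and the $\xi$ are distinct roots with a common imaginary part smaller than $\hbar w'(\nu_a)$.
A nonzero trigonometric sum does not tend to zero. By~\eqref{eq:pointwise}, the combination is therefore not in $X_{w'}$.

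The inclusion $\supset$ in~\eqref{eq:reg} is clear.
For the converse we may insert intermediate admissible weights and subtract quasi-modes at each step.
So we may assume $w'-w\leq\epsilon|z|$, where $\epsilon>0$ is small in terms of the cutoffs and the exponents of $\Op$.
Let $\psi\in X_w$ with $\Op\psi\in Y_{w'}$.

First consider a closed subcone of the sector of a vertex $P$.
There $h=P\cdot z$, and all other exponents of $\Op$ satisfy $\re v\cdot z\leq h-c|z|$.
Solve the identity defining $\Op\psi$ for the term $\E(P)\psi$ and use~\eqref{eq:shift}.
This shows that $\e^{w'+h/2}\psi$ is square integrable on any smaller cone.
Hence $\psi\in H_{w''+h/2}$ for a Lipschitz function $w''\geq w$ that equals $w'$ on each $\operatorname{supp}\nabla\chi_a$ in $|z|\geq1$.

Now put $\psi_a=\wh\chi_a\psi\in X^a_w$ and
\[
g_a=\Op_a\psi_a=\wh\chi_a\Op\psi+[\Op,\wh\chi_a]\psi-(\Op-\Op_a)\wh\chi_a\psi.
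\]
We have $g_a\in Y^a_w$, and each of the three terms on the right is in $Y^a_{w'}$.
For the first this is Lemma~\ref{lem:local}(i). For the second use Lemma~\ref{lem:local}(ii) with $w''$. For the third use~\eqref{eq:gain}.
By Lemma~\ref{lem:side},
\[
\psi_a=G_{a,w}g_a=G_{a,w'}g_a+\sum_\xi b_\xi\,\E(-P^a/2)\delta_\xi,
\]
where the sum is over the roots between the two lines.
Apply $\wh{\wt\chi}_a$ to this identity. The left-hand side changes by a negligible vector, and the first term on the right lands in $X_{w'}$.
Each $\wh{\wt\chi}_a\E(-P^a/2)\delta_\xi$ is congruent modulo $X_{w'}$ to a multiple of the corresponding quasi-mode.
Indeed, for small $\epsilon$, all the exponents $\xi+\i\hbar d$ with $d\neq0$ lie above the line of $w'$.
Summing over $a$ gives $\psi\in X_{w'}+\mathcal N$.
\end{proof}

\begin{corollary}\label{cor:index}
In the setting of Proposition~\ref{prop:reg}, the inclusion $Y_{w'}\subset Y_w$ induces an isomorphism
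\be\label{eq:coker}
Y_{w'}\big/(\Op X_{w'}+\Op\mathcal N)\ \cong\ Y_w\big/\Op X_w.
\ee
For every $m,\kappa$ and every admissible $w$, the index of $\Op:X_w\to Y_w$ is $-\sum_iN_i(w)$.
\end{corollary}
\begin{proof}
The map~\eqref{eq:coker} is injective by~\eqref{eq:reg}.
It is surjective because $Y_{w'}$ is dense in $Y_w$ and $\Op X_w$ is closed of finite codimension.
By~\eqref{eq:reg}, the kernels of $\Op$ on $X_w$ and on $X_{w'}\oplus\mathcal N$ also coincide.
Any two admissible weights have an admissible upper bound.
So for non-resonant $m$ the number $\operatorname{ind}\Op+\sum_iN_i(w)$ does not depend on $w$.
For fixed $w$, both terms are locally constant in $(m,\kappa)$ as long as $w$ is admissible.
Hence this number is the same for all $m,\kappa,w$.
It vanishes for real $m$, $\kappa=0$, and $w=0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:1}}\label{sec:thm1}

Let $m_0\in\M$. Choose an admissible weight $w$ with all $N_i=N_i(w)\geq0$, and put $N=\sum_iN_i$.
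For $\mathbf y=(y_1,\dots,y_N)\in Y_w^N$, consider the operator
\[
\Op\oplus\mathbf y:X_w\oplus\C^N\to Y_w,\qquad(\psi,b)\mapsto\Op\psi+\textstyle\sum_lb_ly_l.
\]
It has index zero by Corollary~\ref{cor:index}.
So there is a finite-rank operator $F$ such that $B(m)=(\Op(m;0)\oplus0)+F$ is invertible for all $m$ in a ball around $m_0$.
We shrink the ball so that $w$ stays admissible on it, and define
\be\label{eq:Omega}
\Omega_w(m,\kappa;\mathbf y)=\det\Bigl(B(m)^{-1}\bigl(\Op(m;\kappa)\oplus\mathbf y\bigr)\Bigr).
\ee
This Fredholm determinant is holomorphic in $(m,\kappa)$.
It is multilinear and alternating in $\mathbf y$, and is unchanged when an element of $\Op X_w$ is added to some $y_l$.
If $\Op$ is not injective on $X_w$, it vanishes.
Otherwise the cokernel has dimension $N$, and $\Omega_w$ is a nonzero form of top degree on it.
A different choice of $F$ multiplies $\Omega_w$ by a nonzero function of $m$ alone.

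Now insert the quasi-modes, ordered first by $i$ and then by $k$:
\be\label{eq:Dw}
\mathcal T_w(m;\kappa)=\Omega_w\Bigl(m,\kappa;\bigl(\Op\psi_{i,k}\bigr)_{1\leq i\leq r,\ 0\leq k<N_i}\Bigr).
\ee
This function is meromorphic in $m$ on the ball, entire in $\kappa$, and independent of the truncation level $L$.

We claim that for non-resonant $m$, neither the vanishing of $\mathcal T_w(m;0)$ nor the ratio $\mathcal T_w(m;\kappa)/\mathcal T_w(m;0)$ depends on $w$.
It suffices to compare two weights $w\leq w'$.
Let $A(\kappa):X_w\oplus\C^N\to Y_w$ and $A'(\kappa):X_{w'}\oplus\C^{N'}\to Y_{w'}$ be the two operators appearing in~\eqref{eq:Dw}.
The $N'-N$ additional quasi-modes lie in $X_w$.
Adding them, with their coefficients, to the first component defines a map $\iota(\kappa):X_{w'}\oplus\C^{N'}\to X_w\oplus\C^N$.
It is polynomial in $\kappa$ and satisfies $A\iota=A'$.
By Proposition~\ref{prop:reg}, $\iota$ is injective, and $Ax\in Y_{w'}$ implies that $x$ is in the range of $\iota$.
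In particular $A(0)$ and $A'(0)$ have isomorphic kernels.
Both have index zero, so they are invertible simultaneously.
When they are, Lemma~\ref{lem:compare}, applied on each complex line through $\kappa=0$, shows that the two ratios agree.

Near real masses we may take $w=0$. Then $N=0$, $\mathcal T_0(m;0)\neq0$, and the ratio is~\eqref{eq:Xi}.
Non-resonant masses are dense and $\M$ is connected, so $\mathcal T_w(\,\cdot\,;0)$ does not vanish identically on any ball.
The ratios therefore glue to a meromorphic function on $\M\times\C^g$ extending $\Xi$, with poles depending on $m$ only.\qed

\medskip

We record one consequence.
For $z_0\in\R^2$, a unitary translation of phase space sends $\E(v)$ to $\e^{-v\cdot z_0}\E(v)$. Hence
\be\label{eq:cov}
\Xi\Bigl((m_i+u_i\cdot z_0)_i;\bigl(\e^{(P_1-\mu_j)\cdot z_0}\kappa_j\bigr)_j\Bigr)=\Xi(m;\kappa)
\ee
for real $m$ and $z_0$.
By Theorem~\ref{thm:1} this holds for all complex $m$ and $z_0$.
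Taking $z_0=2\pi\i(v_2,-v_1)$ with $v\in\Z^2$ gives
\be\label{eq:Xiperiod}
\Xi\bigl(m+2\pi\i D(v);\kappa^v\bigr)=\Xi(m;\kappa).
\ee

\section{Proof of Theorem~\ref{thm:2}}\label{sec:thm2}

\subsection{The bilinear identity}

Fix a non-resonant $m$ such that $\mathcal T_w(m+2\pi\i n;0)\neq0$ for all $n\in\Z^r_0$.
By Section~\ref{sec:thm1}, this excludes a countable union of hypersurfaces.
Replacing $m$ by $m+2\pi\i n$ changes neither $\Op$ nor the set of roots. It only relabels $\psi_{i,k+n_i}$ as $\psi_{i,k}$.
For an admissible $w$ and $n\in\Z^r_0$ with $n_i\leq N_i=N_i(w)$, define
\be\label{eq:tauw}
\tau^w_n(\kappa)=(-1)^{\sum_{i<j}N_in_j}\;\Omega_w\Bigl(m,\kappa;\bigl(\Op\psi_{i,k}\bigr)_{1\leq i\leq r,\ n_i\leq k<N_i}\Bigr).
\ee
By the construction of $\Xi$,
\be\label{eq:tauXi}
\tau^w_n(\kappa)=\tau^w_n(0)\,\Xi(m+2\pi\i n;\kappa),\qquad\tau^w_n(0)\neq0.
\ee
Put $C_n=\tau^w_n(0)/\tau^w_0(0)$, for $w$ large enough.

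This number does not depend on $w$.
Indeed, let $w\leq w'$ and $\kappa=0$, and move the additional arguments of $\Omega_{w'}$ to the last positions.
By~\eqref{eq:coker}, the resulting function of the first $N$ arguments is a top-degree form on $Y_w/\Op X_w$. It is therefore a constant multiple of $\Omega_w$.
The permutation has sign $(-1)^{\sum_{i<j}(N_i'-N_i)(N_j-n_j)}$, and its dependence on $n$ is cancelled by the prefactors in~\eqref{eq:tauw}.

Thus $\tau_n=\tau^w_n/\tau^w_0(0)$ for all large $w$.
Let $|n|=-2$ and take $w$ with $N_i>n_i$ for all $i$.
If $\Op$ is not injective on $X_w$, all terms of~\eqref{eq:hirota} vanish.
Otherwise the $N+2$ vectors $\Op\psi_{i,k}$, $n_i\leq k<N_i$, define an $N\times(N+2)$ matrix in the $N$-dimensional cokernel.
Up to the prefactor in~\eqref{eq:tauw}, $\tau^w_{n+e_i+e_j}$ is the maximal minor that omits the first column of the $i$th block and the first column of the $j$th block.
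The product of the two prefactors is the same in the three terms of~\eqref{eq:hirota}.
So~\eqref{eq:hirota} is the three-term Pl\"ucker relation for this matrix.

\subsection{Quasi-periodicity}

By~\eqref{eq:Xiperiod}, it suffices to prove~\eqref{eq:period} at $\kappa=0$.
Let $v\in\Z^2$, $D_i=u_i\w v$, and $\wt\E=\E(2\pi v/\hbar)$, where $u_i\w v$ stands for $u_i\wedge v$.
By~\eqref{eq:weyl}, $\wt\E$ commutes with $\Op(m;0)$.
It maps $X_w$ and $Y_w$ isomorphically onto $X_{\wt w}$ and $Y_{\wt w}$, where $\wt w=w-2\pi v\cdot z/\hbar$.
The weight $\wt w$ is admissible, with $N_i(\wt w)=N_i(w)+D_i$.

Since $v=(v\wedge u_i^*)u_i+D_iu_i^*$, equations~\eqref{eq:weyl} and~\eqref{eq:action} give
\be\label{eq:phi}
\wt\E\,\E(-P_i/2)\delta_{\xi_{i,k}}=\varphi_{i,k}\,\E(-P_i/2)\delta_{\xi_{i,k+D_i}},\qquad
\varphi_{i,k}=(-1)^{v\wedge P_i}\exp\Bigl[\frac{2\pi}\hbar(v\wedge u_i^*)(\xi_{i,k}+\pi\i D_i)\Bigr].
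\ee
Hence $\wt\E\Psi_{i,k}-\varphi_{i,k}\Psi_{i,k+D_i}$ is a formal solution with exponents in $\xi_{i,k+D_i}+\i\hbar(\mathcal D_a\setminus\{0\})$.
Each of its components with least imaginary part is annihilated by $R_a(\y)$.
By non-resonance, such a component is a multiple of the first term of some $\Psi_{i,k'}$ with $k'>k+D_i$.
We subtract that multiple of $\Psi_{i,k'}$ and repeat.
The commutator of $\wt\E$ with $\wh\chi_a$ contributes only negligible vectors. We conclude that
\[
\wt\E\,\psi_{i,k}\in\varphi_{i,k}\,\psi_{i,k+D_i}+\operatorname{span}\{\psi_{i,k'}:\ k+D_i<k'<N_i(\wt w)\}+X_{\wt w}.
\]
So $\wt\E$ acts by a triangular matrix on the arguments of~\eqref{eq:tauw}.
It also identifies the two cokernels, so it carries $\Omega_w$ to a constant multiple of $\Omega_{\wt w}$.
Up to a factor independent of $n$, we obtain
\be\label{eq:ratio}
\frac{C_{n+D(v)}}{C_n}\ \propto\ (-1)^{\sum_{i<j}D_in_j}\prod_{i=1}^r\ \prod_{k=n_i}^{N_i-1}\varphi_{i,k}^{-1}.
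\ee
For $n_i\geq0$ we have $\sum_{k=0}^{n_i-1}(\xi_{i,k}+\pi\i D_i)=n_i\bigl(m_i+\pi\i(n_i+D_i)\bigr)$, and the same formula holds for $n_i<0$ with the usual convention for sums.
The exponentials in~\eqref{eq:ratio} thus give a constant times $\gamma_v(n)$.
Since $\sum_{i<j}D_i=(P_j-P_1)\wedge v$ for each $j$, the signs give a constant times
\[
(-1)^{\sum_jn_j\left[(P_j-P_1)\wedge v+v\wedge P_j\right]}=(-1)^{|n|\,v\wedge P_1}=1.
\]
Setting $n=0$ identifies the remaining constant as $C_{D(v)}$.\qed

\subsection{Connection with cluster integrable systems}\label{sec:cluster}

We use the following facts about minimal graphs; see~\cite{GK,Fock,BCT}.
The zig-zag paths can be labelled by $1,\dots,r$ so that the $i$th path has homology class $u_i$.
On the universal cover, the discrete Abel map $n(\cdot)$ takes values in $\Z^r$, with $|n|=0$ on faces, $|n|=1$ on black vertices, and $|n|=-1$ on white vertices. It has three properties.
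\begin{itemize}
\item If the edge $bw$ lies on the zig-zag paths $i$ and $j$, then $n(b)=n(w)+e_i+e_j$, and the two adjacent faces have labels $n(w)+e_i$ and $n(w)+e_j$.
\item For a suitable orientation of the torus, translation by $v\in\Z^2$ adds $D(v)$.
\item The four zig-zag paths $i,j,k,l$ around a quadrilateral face are cyclically ordered. The face has label $n+e_i+e_k$ for some $n$, and its neighbors, in order, have labels $n+e_i+e_j$, $n+e_j+e_k$, $n+e_k+e_l$, $n+e_l+e_i$. The spider move replaces the label of the face by $n+e_j+e_l$ and keeps the others.
\end{itemize}

\begin{proof}[Proof of Corollary~\ref{cor:cluster}]
The weight of a face is the alternating product of the weights of its edges.
This equals the alternating product of $\tau_{n(f')}$ over its neighbors $f'$.
By the third property, \eqref{eq:hirota} is the cluster exchange relation for the variables $\tau_{n(f)}$.
The exchange relation implies that these alternating products change by mutation.

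The function $\gamma_v(n)$ is a product of functions of the single variables $n_i$.
By~\eqref{eq:period} and the first two properties, translation by $v$ divides the weight of an edge $bw$ by $C_{D(v)}^2\gamma_v(n(b))\gamma_v(n(w))$.
This is a gauge transformation, so the face weights are periodic.

Let $v,v'$ be a basis of $\Z^2$, let $b$ be a black vertex, and put $n=n(b)$.
The product of the face weights over the torus is the alternating product along a closed loop.
The loop consists of a path from $b$ to $b+v$, a path from $b$ to $b+v'$, and their translates.
The gauge factors telescope along these paths, leaving the following quantity or its inverse:
\[
\frac{\gamma_v(n+D(v'))\,\gamma_{v'}(n)}{\gamma_{v'}(n+D(v))\,\gamma_v(n)}
=\exp\Bigl[\frac{2\pi}\hbar(v\wedge v')\sum_i\bigl(m_i+2\pi\i n_i+\pi\i\,u_i\wedge(v+v')\bigr)\Bigr]=q^{\,v\wedge v'}.
\]
Here we used $(v\wedge u_i^*)(u_i\wedge v')-(v'\wedge u_i^*)(u_i\wedge v)=v\wedge v'$, together with $\sum_im_i=0$, $\sum_iu_i=0$, and $|n|=1$.
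\end{proof}

\section{Proof of Theorem~\ref{thm:3}}\label{sec:thm3}

Let $\Delta=[0,1]^2$ and $P_1=0$.
Then $u_1,\dots,u_4$ are $(1,0),(0,1),(-1,0),(0,-1)$, and we take $u_i^*=u_{i+1}$, with indices modulo $4$.
The operator~\eqref{eq:square} corresponds to $m=(0,-t,t,0)$.
By~\eqref{eq:cov}, every $m$ can be brought to this form, with $t=m_1+m_3$, by a translation which rescales $\kappa$.

Let $m$ be as in Theorem~\ref{thm:2}, and put $v=(1,0)$, $v'=(0,-1)$.
Then $D(v)=e_4-e_2$ and $D(v')=e_3-e_1$.
Equation~\eqref{eq:hirota} with $n=-e_1-e_2$ reads
\be\label{eq:sq}
\tau_{e_3-e_2}\,\tau_{e_2-e_3+D(v+v')}=\tau_0\,\tau_{D(v+v')}+\tau_{D(v)}\,\tau_{D(v')}.
\ee
By~\eqref{eq:gamma}, $\gamma_{v'}(D(v))=\e^{2\pi(m_2+m_4)/\hbar}=\e^{-2\pi t/\hbar}$.
So~\eqref{eq:period} gives $C_{D(v)}C_{D(v')}=\e^{2\pi t/\hbar}C_{D(v+v')}$.
Moreover $\kappa^{-v}=\e^{-2\pi\i\beta}\kappa$ and $\kappa^{-v'}=\e^{-2\pi\i\alpha}\kappa$.

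Divide~\eqref{eq:sq} by $C_{D(v+v')}$ and apply~\eqref{eq:Xiperiod} and~\eqref{eq:cov}.
The right-hand side becomes that of~\eqref{eq:thm3}.
The left-hand side becomes $\Xi(t+2\pi\i;\kappa)\,\Xi(t-2\pi\i;\e^{-2\pi\i(\alpha+\beta)}\kappa)$, multiplied by a factor independent of $\kappa$.
Setting $\kappa=0$ shows that this factor is $1+\e^{2\pi t/\hbar}$.
This proves~\eqref{eq:thm3} for a dense set of $t$, and hence identically.\qed

\subsection{Connection with the \texorpdfstring{$q$}{q}-Painlev\'e VI equation}\label{sec:PVI}

Let $\Delta=[0,2]^2$, $P_1=0$, $g=1$, and $\mu_1=(1,1)$. This is the curve studied in~\cite{BGKNT,MN}.
Its sides $a=1,\dots,4$ have $I_a=\{2a-1,2a\}$, and we again take $u_a^*=u_{a+1}$.
Fix $m$ and $\kappa$ as in Corollary~\ref{cor:cluster}.
For $j\in\Z^4$ with $|j|=0$, and for $l\in\Z$, put
\[
T(j)=\tau_{\sum_a\left(\lceil j_a/2\rceil e_{2a-1}+\lfloor j_a/2\rfloor e_{2a}\right)},\qquad
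\lambda_a(2l)=\e^{2\pi\xi_{2a-1,l}/\hbar},\qquad\lambda_a(2l+1)=\e^{2\pi\xi_{2a,l}/\hbar}.
\]
Let $\epsilon_1,\dots,\epsilon_4$ be the standard basis of $\Z^4$. For $|j|=-2$ define
\[
Y(j)=\frac{T(j+\epsilon_1+\epsilon_2)\,T(j+\epsilon_3+\epsilon_4)}{T(j+\epsilon_1+\epsilon_4)\,T(j+\epsilon_2+\epsilon_3)}.
\]

\begin{proposition}
The sequence $f_s=1/Y(0,-2-s,s,0)$, $s\in\Z$, satisfies
\be\label{eq:PVI}
f_{s+1}\,f_{s-1}=B_{s-1}\,\frac{(f_s+A_s)(f_s+A_s')}{(f_s+1)(f_s+B_s)},
\ee
where
\[
A_s=\lambda_1(0)\lambda_3(s),\qquad A_s'=\frac1{\lambda_2(-2-s)\lambda_4(0)},\qquad B_s=\lambda_1(0)\lambda_2(-3-s)\lambda_3(s)\lambda_4(1).
\]
\end{proposition}

We have $A_{s+2}=qA_s$, $A'_{s+2}=qA'_s$, and $B_{s+2}=B_s$.
So the even and odd steps of~\eqref{eq:PVI} form the $q$-Painlev\'e VI system of Jimbo and Sakai~\cite{JS}.
The passage from a periodic octahedron recurrence to this system is known, see e.g.~\cite{Okubo}; we include it in order to fix the parameters.

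\begin{proof}
Apply~\eqref{eq:hirota} with one index on each side of $\Delta$.
It expresses $1+Y(j)$ and $1+Y(j)^{-1}$ as monomials in the $T$'s. Substituting these monomials shows that
\be\label{eq:Ysystem}
Y(j-\epsilon_2+\epsilon_3)\,Y(j-\epsilon_1+\epsilon_4)=\frac{\bigl(1+Y(j)\bigr)\bigl(1+Y(j-\epsilon_1-\epsilon_2+\epsilon_3+\epsilon_4)\bigr)}{\bigl(1+Y(j-\epsilon_2+\epsilon_4)^{-1}\bigr)\bigl(1+Y(j-\epsilon_1+\epsilon_3)^{-1}\bigr)}.
\ee
The translations $v=(0,1)$ and $v=(1,0)$ shift $j$ by $2\epsilon_1-2\epsilon_3$ and by $2\epsilon_4-2\epsilon_2$, respectively.
For these two vectors, \eqref{eq:period} gives
\be\label{eq:Yrel}
Y(j)\,Y(j+\epsilon_1-\epsilon_3)=\lambda_2(j_2)\lambda_4(j_4),\qquad
Y(j)\,Y(j-\epsilon_2+\epsilon_4)=\frac1{\lambda_1(j_1)\lambda_3(j_3)}.
\ee
Take $j=(0,-2-s,s,0)$. By~\eqref{eq:Yrel}, the right-hand side of~\eqref{eq:Ysystem} equals
\[
\frac{(1+1/f_s)(1+B_s/f_s)}{(1+A_s/f_s)(1+A_s'/f_s)},
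\]
and the left-hand side equals $B_{s-1}/(f_{s+1}f_{s-1})$. This is~\eqref{eq:PVI}.
\end{proof}

\appendix

\section{Comparison of two determinants}\label{app}

\begin{lemma}\label{lem:compare}
Let $X,X',Y,Y'$ be Hilbert spaces, with $Y'$ continuously included in $Y$.
Let $A(\zeta):X\to Y$, $A'(\zeta):X'\to Y'$, and $\iota(\zeta):X'\to X$ be polynomials in $\zeta\in\C$ with bounded coefficients.
Suppose that $A(0)$ and $A'(0)$ are invertible, and that the other coefficients of $A$ and $A'$ lie in every Schatten class.
Suppose also that, for every $\zeta$, we have $A\iota=A'$, the map $\iota$ is injective, and $Ax\in Y'$ implies $x\in\iota X'$. Then
\[
\det\bigl(A(0)^{-1}A(\zeta)\bigr)=\det\bigl(A'(0)^{-1}A'(\zeta)\bigr).
\]
\end{lemma}
\begin{proof}
We have $|\det(1+K)|\leq\exp(C_p\|K\|_p^p)$ for $0<p\leq1$.
So both sides are entire functions of order zero, equal to $1$ at the origin.
By Hadamard's theorem it suffices to show that they vanish to the same order at each point $\zeta_0$.

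Put $\epsilon=\zeta-\zeta_0$. Near $\zeta_0$, reduce $A$ to a finite matrix by a Schur complement and bring that matrix to Smith normal form.
This shows that, for large $L$, the order of vanishing equals the dimension of the kernel of $A$ on $X[\epsilon]/(\epsilon^L)$.
The same holds for $A'$.

The map $\iota$ sends the kernel of $A'$ injectively into the kernel of $A$.
To see that it is onto, let $x\in X[\epsilon]/(\epsilon^L)$ be such that $Ax$ has coefficients in $Y'$.
The constant term of $x$ is $\iota(\zeta_0)x_0'$ for some $x_0'\in X'$.
Then $x-\iota x_0'=\epsilon\wt x$, where $A\wt x$ has coefficients in $Y'$ modulo $\epsilon^{L-1}$.
By induction on $L$ we get $x=\iota x'$ for some $x'$, and $Ax=0$ implies $A'x'=0$.
\end{proof}

\end{document}
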